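# The existence of cyclic Steiner systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $k\ge3$ and let $n$ be large. We prove that a cyclic $S(2,k,n)$ exists if and only if $n\equiv1$ or $k \pmod{k(k-1)}$, and we determine the exact size of an optimal $(n,k,1)$ optical orthogonal code. We also prove that cyclic Steiner quadruple systems exist for all large admissible orders, and that for every $2\le t<k$ there are cyclic $S(t,k,n)$ for all large $n$ in an arithmetic progression. These results follow from one theorem: for large groups, the only obstructions to a difference family are linear congruences.

## 1. Introduction

A Steiner system $S(t,k,n)$ is a family of $k$-subsets (blocks) of an $n$-set such that every $t$-subset lies in exactly one block. It is *cyclic* if its point set is $\mathbb Z_n$ and it is invariant under translation.

Keevash [Ke1] proved that, for large $n$, an $S(t,k,n)$ exists whenever $n$ is *admissible*, meaning that $\binom{k-i}{t-i}$ divides $\binom{n-i}{t-i}$ for $0\le i<t$. His theorem gives no control over automorphisms. The existence problem for cyclic systems goes back to Netto and Heffter in the 1890s.

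### Previous results

* **$t=2$.** The condition $n\equiv 1,k\pmod{k(k-1)}$ is necessary (see [BS, §5.1]). Peltesohn [Pe] settled $k=3$ in 1939, and Zhang, Feng and Wang [ZFW] settled $k=4$ in 2022. For general $k$, Wilson [W1] treated large primes $n\equiv1\pmod{k(k-1)}$. Recursive constructions such as [Bu] give further orders with special factorisations.
* **Optical orthogonal codes** [CSW]. Let $\Phi(n,k)$ be the largest number of $k$-subsets of $\mathbb Z_n$ whose internal differences $x-y$ ($x\neq y$) are all distinct. This is known for $k=3$ [BW]; for results on $k=4$ see [ZFW, ZZC]. For general parameters, Chee's invariant Erdős–Hanani theorem [Ch] gives cyclic packings that cover a $1-o(1)$ fraction of the $t$-sets. It therefore gives $\Phi(n,k)$ asymptotically.
* **$t=3$, $k=4$.** Many infinite families are known [FC], but the set of possible orders was undetermined (see [KKW]). Liu and Feng [LF] treat the symmetric cyclic systems, whose orders obey extra restrictions.

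To my knowledge, the cyclic $S(2,k,n)$ problem was not settled for large $n$ for any $k\ge5$. Likewise, only finitely many nontrivial point-transitive Steiner systems with $t\ge4$ were known, and none with $t\ge6$.

### New results

Throughout, $k$ is fixed and $n$ is sufficiently large in terms of $k$.

**Theorem 1.** Let $k\ge3$.

(a) A cyclic $S(2,k,n)$ exists if and only if $n\equiv1$ or $k\pmod{k(k-1)}$.

(b) If $n\equiv 1\pmod{k(k-1)}$, then every group of order $n$ acts regularly on the points of some $S(2,k,n)$.

(c) We have $\Phi(n,k)=\lfloor (n-1)/(k(k-1))\rfloor$, with one exception: $\Phi(n,k)$ is one less when $k$ is odd, $n\equiv2\pmod{k(k-1)}$, and $n\equiv4$ or $6\pmod 8$.

**Theorem 2.** A cyclic $S(3,4,n)$ exists if and only if $n\equiv2$ or $4\pmod 6$.

**Theorem 3.** Let $2\le t<k$.

(a) A cyclic $S(t,k,n)$ exists if $n\equiv t-1\pmod{(t-1)\,k!}$.

(b) If $n$ is admissible and coprime to $k!$, then every group of order $n$ acts regularly on the points of some $S(t,k,n)$.

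We do not estimate how large $n$ must be, and Theorem 3 does not claim to list all possible orders.

To state the general theorem, let a group $\Gamma$ of order $n$ act on itself by left multiplication. A *$t$-graph* is a set of $t$-sets, called edges. A *clique* is a set all of whose $t$-subsets are edges.

Let $G$ be a $\Gamma$-invariant $t$-graph on $\Gamma$, and let $\mathcal O$ be its set of edge orbits. A *difference family* for $G$ is a list of $k$-cliques whose $t$-subsets, taken together, represent each orbit in $\mathcal O$ exactly once. If the edges have trivial stabilisers, the translates of these cliques cover every edge exactly once.

A function from the $t$-subsets of a set to $\mathbb Q/\mathbb Z$ is *null* if it sums to zero over the $t$-subsets of every $k$-set.

**Theorem 4.** Let $2\le t<k$. If $t=2$, assume that $\Gamma$ is cyclic or has odd order. Suppose that every edge of $G$ has trivial stabiliser, and that every $(t-1)$-set lies in at most $\log n$ non-edges. Then $G$ has a difference family if and only if
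$$\sum_{o\in\mathcal O}F(o)=0\quad\text{for every $\Gamma$-invariant null function $F$ on }\tbinom{\Gamma}{t}.\tag{$*$}$$

Necessity follows by summing $F$ over the cliques of a difference family. Sections 2–6 prove sufficiency, and Section 7 deduces Theorems 1–3.

### Method

Our use of block-breaking follows Dukes and Ling [DL]. They obtain designs with a global property, high dimension, without reopening the proof of Wilson's existence theorem. They start from a master structure in which the property is automatic, an affine space. They then inflate its points, break up its blocks using the unconstrained existence theorem, and truncate to meet the arithmetic conditions. Each operation preserves the property.

We also break up the blocks of a master structure, with symmetry in place of dimension.

1. The master blocks are the translates of a few random subsets of $\Gamma$, called *hosts*, of size slightly above $n^{1-1/t}$. They cover each $t$-set only about $n^\varepsilon$ times.
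2. Choosing one representative of each orbit inside the hosts gives fairly dense quasirandom $t$-graphs. *Any* way of breaking these into cliques is a difference family, so Keevash's theorem can be used as it stands.
3. The main work is to make these $t$-graphs divisible. We use an inflation of the points when $t\ge3$, and we trim off a few blocks when $t=2$.

## 2. Tools

A $t$-graph, or an integer vector indexed by $t$-sets, is *divisible* if every $i$-set with $0\le i<t$ has degree divisible by $\binom{k-i}{t-i}$. A *decomposition* is a set of $k$-cliques covering each edge exactly once. We write $Sx$ for $S\cup\{x\}$, and call $x$ a *neighbour* of the $(t-1)$-set $S$ if $Sx$ is an edge.

**Theorem A** (Keevash [Ke1, Theorem 1.10]). Let $2\le t<k$ and $h=2^{50k^3}$. For every $\theta>0$ there is $\alpha\in(0,1/10)$ such that, for large $v$, a divisible $t$-graph on $v$ vertices has a decomposition provided that:

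(i) any $h$ or fewer $(t-1)$-sets have at least $v^{1-\alpha}$ common neighbours;

(ii) its $k$-cliques can be given weights in $[v^{t-k-\alpha},v^{t-k+\alpha}]$ so that every edge receives total weight $1\pm v^{-\theta}$.

This is the special case $\omega=v^{-2th\alpha}$, $c=v^{-\theta}$ of the cited theorem. Condition (ii) gives its regularity hypothesis. Condition (i) gives its extendability hypothesis, by embedding one vertex at a time.

**Theorem B** (Graver and Jurkat [GJ], Wilson [W2]). On at least $k+t$ points, every divisible integer vector is an integer combination of the edge sets of $k$-cliques.

Consequently a null function $F$ sums to zero against every divisible vector. In particular $k!\,F=0$.

The next lemma is essentially due to Alon, Linial and Meshulam [ALM]; see also [LMP].

**Lemma 5.** Let $W$ be a finite abelian group with $MW=0$. Let $s$ be even, with $(1-1/M)^{s/2}\log_2|W|<1$. If each of $s$ lists of elements generates $W$, then every element of $W$ is the sum of a sublist of their concatenation.

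*Proof.* Let $S_i$ be the set of sublist sums of the $i$th list. Its $M$-fold sumset is $W$. Plünnecke's inequality [TV, §6.5] says that if $|Y+S|\le K|Y|$, then the $M$-fold sumset of $S$ has size at most $K^M|Y|$. Hence, for nonempty $Y\subseteq W$,
$$\log_2\frac{|W|}{|Y+S_i|}\le\Big(1-\frac1M\Big)\log_2\frac{|W|}{|Y|}.$$
So $S_1+\dots+S_{s/2}$ and $S_{s/2+1}+\dots+S_s$ each contain more than half of $W$. Their sum is therefore $W$. ∎

**Concentration.** "With high probability" (whp) means with probability $1-n^{-\omega(1)}$, so we may impose polynomially many such events at once.

Consider a sum of $[0,1]$-valued terms. Suppose each term depends on $O(1)$ members of a family of independent variables, and each variable affects $O(1)$ terms. The sum then splits into $O(1)$ sums of independent terms. By Chernoff's bound, if its mean is at most $\mu$, where $\mu\ge n^{\Omega(1)}$, then whp it is within $\mu^{3/5}$ of its mean.

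The next lemma lets us apply this to variables indexed by orbits.

**Lemma 6.** Let $\Gamma$ be as in Theorem 4, and let $S\ne S'$ be $(t-1)$-subsets of $\Gamma$.

(a) Each orbit of $t$-sets contains at most $t$ sets of the form $Sx$.

(b) Only $O(1)$ points $x\notin S\cup S'$ have $Sx$ and $S'x$ in the same orbit.

*Proof.* (a) At most $t$ translates of a $t$-set contain a given point of $S$.

(b) Suppose that $\gamma$ maps $Sx$ to $S'x$. Then $\gamma\ne1$, so $x\in\gamma S$ and $\gamma x\in S'$. It suffices to bound the number of possible $\gamma$. If $t\ge3$, then $\gamma$ maps some point of $S$ into $S'$, which leaves at most $t^2$ choices. If $t=2$, then $\gamma^2S=S'$, which determines $\gamma^2$. An element of a cyclic or odd-order group has at most two square roots. ∎

## 3. The master structure

Put $\beta=2^{-k}/10$ and $\theta=\beta/4$, and take $h,\alpha$ from Theorem A. Fix $\varepsilon>0$ sufficiently small in terms of these constants. Put
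$$\lambda=n^\varepsilon,\qquad p=(\lambda/n)^{1/t},\qquad m=pn\ge n^{1/2}.$$

Choose a generating set $B_0=B_0^{-1}$ of $\Gamma$ with $1\in B_0$ and $|B_0|\le 2\log_2n+1$. If $t\ge3$, let $B$ be the set of products of $2t$ elements of $B_0$. If $t=2$, let $B=\{1\}$.

Define $p'$ by $(1-p')^{t+1}=1-p$, so that $p'\ge p/(t+1)$. Let $Z_0,\dots,Z_t$ be independent random subsets of $\Gamma$, each containing each point independently with probability $p'$. For each tuple $b=(b_1,\dots,b_t)$ of elements of $B$, define the *host*
$$P_b=Z_0\cup (Z_1\cdot b_1)\cup\dots\cup (Z_t\cdot b_t).$$
Thus each point $z$ of $Z_1,\dots,Z_t$ is inflated to the cluster $z\cdot B$, and a host selects a point from each cluster.

There are $J=|B|^t=(\log n)^{O(1)}$ hosts. Each host, taken alone, contains each point independently with probability $p$. By concentration, we may fix the $Z_i$ so that the following hold, uniformly.

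* **(P1)** $|P_b|=(1+o(1))m$ for all $b$.
* **(P2)** For every $t$-set $T$ and every $b$, there are $(1+o(1))\lambda$ elements $\gamma$ with $\gamma T\subseteq P_b$.
* **(P3)** For all $x_1,\dots,x_t\in\Gamma$, some $\gamma$ satisfies $\gamma x_i\in Z_i$ for $1\le i\le t$.
* **(P4)** If $t\ge3$, then $|Z_0\cap\gamma^{-1}Z_0|\ge n^{1/4}$ for every $\gamma$.

Indeed, the relevant means are $m$, $\lambda$, $\Theta(\lambda)$ and at least $np'^2\ge n^{1/3}$, respectively.

A *position* of an orbit $o\in\mathcal O$ is a pair $(b,T)$ with $T\in o$ and $T\subseteq P_b$. Since edges have trivial stabilisers, (P2) shows that $o$ has $N(o)=(1+o(1))J\lambda$ positions.

Choose a position $a(o)$ uniformly at random, independently for each $o$. Let $H_b$ be the $t$-graph on $P_b$ consisting of those $T$ for which $(b,T)$ was chosen.

Put $d=1/(J\lambda)\ge n^{-2\varepsilon}$. Let $\pi(T)=1/N(o)$ for $T\in o\in\mathcal O$, and let $\pi(T)=d$ for $T\notin G$. Then $\pi(T)=(1+o(1))d$ for every $t$-set $T$.

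Call a $t$-graph $H'$ on $P_b$ *close* to $H_b$ if every $(t-1)$-set lies in at most $m^{1-2\theta}$ edges of the symmetric difference of $H'$ and $H_b$.

**Lemma 7 (breaking up the hosts).** Whp, for every $b$, every $t$-graph $H'$ close to $H_b$ satisfies (i) and (ii) of Theorem A. In particular, $H'$ has a decomposition if it is divisible.

*Proof.* Write $P=P_b$ and $v=|P|$. Fix a family $\mathcal A$ of at most $h$ subsets of $P$ of size $t-1$. Fix numbers $c_x\in[0,1]$ for $x\in P\setminus\bigcup\mathcal A$. We claim that whp every close $H'$ satisfies
$$\sum_x c_x\prod_{S\in\mathcal A}\frac{\mathbf 1[Sx\in H']}{\pi(Sx)}=\sum_xc_x\pm m^{1-3\theta/2}.\tag{1}$$

First take $H'=H_b$. Each term is at most $n^{3h\varepsilon}$. By Lemma 6(b), for all but $O(\log n)$ points $x$, the sets $Sx$ are edges of $G$ in distinct orbits. The term for such an $x$ has mean exactly $c_x$. By Lemma 6(a), each orbit affects $O(1)$ terms. Concentration, after rescaling, gives (1) with error at most $m^{2/3}$.

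Passing to a close $H'$ changes at most $hm^{1-2\theta}$ terms. Since $\varepsilon$ is small, (1) follows. We use (1) for polynomially many choices of $\mathcal A$ and $(c_x)$, none depending on the $a(o)$.

Taking all $c_x=1$ gives at least $mn^{-3h\varepsilon}/2\ge v^{1-\alpha}$ common neighbours. This proves (i).

For (ii), we first write $\pi$ as a positive combination of cliques, in the spirit of regularity boosting [GKLO]. Let $U\subseteq P$ have size $k+t$. The inclusion matrix between the $t$-subsets and the $k$-subsets of $U$ is square, and it is invertible [Go]. So there are numbers $z_U(Q)$, indexed by the $k$-subsets of $U$, with
$$\sum_{T\subseteq Q\subseteq U}z_U(Q)=\pi(T)\qquad\text{for all $t$-sets }T\subseteq U.$$
The matrix is fixed and $\pi=(1+o(1))d$, so $z_U(Q)=(1+o(1))d/\binom kt$.

For $k$-sets $Q$, and for sets $K$ with $t\le|K|<k$, define
$$y(Q)=\binom{v-t}{k}^{-1}\sum_{U\supseteq Q}z_U(Q),\qquad y(K)=\sum_{Q\supseteq K}y(Q).$$
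Then $y(T)=\pi(T)$ for $t$-sets $T$, and $y(K)=\Theta(dv^{t-|K|})$ for $t\le |K|\le k$. For $|K|<k$ we also have $\sum_{x\notin K}y(Kx)=(k-|K|)y(K)$.

For a clique $K$ of $H'$ with $t\le |K|\le k$, put
$$w(K)=y(K)\Big/\prod_{T\in\binom Kt}\pi(T).$$
For $|K|<k$, apply (1) with $\mathcal A=\binom K{t-1}$ and with $c_x=\Theta(1)$ proportional to $y(Kx)$. This gives
$$\sum_{x\notin K:\ Kx\text{ a clique of }H'}w(Kx)=\big(1\pm O(m^{-3\theta/2})\big)(k-|K|)\,w(K).$$
Every edge $T$ has $w(T)=1$. Iterate the last equation $k-t$ times and divide by $(k-t)!$. We find that the $k$-cliques containing $T$ have total weight $1\pm v^{-\theta}$. Finally, each $k$-clique has weight $\Theta(d^{1-\binom kt}v^{t-k})$, which lies in the required range. ∎

## 4. Making the hosts divisible

Let
$$A=\prod_b\ \prod_{S\subseteq P_b,\ |S|<t}\mathbb Z\Big/\binom{k-|S|}{t-|S|}\mathbb Z .$$
Then $k!\,A=0$ and $\log|A|\le n^{O(1)}$. For a $t$-set $T\subseteq P_b$, let $\partial(b,T)\in A$ have entry $1$ in each coordinate $(b,S)$ with $S\subseteq T$, and $0$ elsewhere. The $H_b$ are all divisible exactly when the *defect*
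$$\xi=\sum_{o\in\mathcal O}\partial a(o)$$
is zero.

We allow two kinds of *adjustment*.

* A **move** changes the position of one orbit.
* A **trim** takes a $k$-clique of $G$ whose edges lie in distinct orbits. It sets this clique aside as a member of the difference family, and deletes the representatives of its orbits from the $H_b$.

The *value* of an adjustment is the resulting change in the defect. Adjustments involving disjoint sets of orbits can be performed independently, and their values add.

A character $\chi:A\to\mathbb Q/\mathbb Z$ defines functions $f_b(T)=\chi(\partial(b,T))$. Each $f_b$ is null on $P_b$, because cliques are divisible. Call $\chi$ *global* if all the $f_b$ are restrictions of one invariant null function on $\binom\Gamma t$.

Let $W\le A$ be the common kernel of the global characters. Then $\xi\in W$ by $(*)$. The value of a move lies in $W$ by invariance, and the value of a trim lies in $W$ by invariance and nullity.

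Call a family of adjustments *complete* if every character that vanishes on their values is global. By duality for finite abelian groups, the values of a complete family generate $W$.

Put $s=2\lceil(\log n)^2\rceil$.

**Proposition 8.** The positions $a(o)$ can be chosen so that the conclusion of Lemma 7 holds and there are $s$ complete families with the following properties.

1. No orbit is involved in two of the adjustments.
2. Performing any subset of the adjustments turns each $H_b$ into a $t$-graph close to it.

*Proof of Theorem 4, assuming Proposition 8.* By Lemma 5 with $M=k!$, some subset of the adjustments has total value $-\xi$. Perform these adjustments. The resulting $t$-graphs are divisible and close to the $H_b$, so they have decompositions by Lemma 7. The cliques of these decompositions, together with the cliques set aside, represent every orbit exactly once. ∎

## 5. Proposition 8 for $t\ge3$

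The purpose of the inflation is the following local-to-global statement. Its proof uses alternating sums like the octahedra of [GJ].

**Lemma 9.** Suppose that $F:\binom\Gamma t\to\mathbb Q/\mathbb Z$ sums to zero on every $k$-set contained in a translate of a host. Then $F$ is null.

*Proof.* Put $\Psi(Q)=\sum_{T\in\binom Qt}F(T)$. Take $r$ pairs $(x_1,x_1'),\dots,(x_r,x_r')$ on $2r$ distinct points, and a $(k-r)$-set $R$ avoiding these points. Define the *$r$th difference*
$$D=\sum_{z_i\in\{x_i,x_i'\}}(-1)^{|\{i:\,z_i=x_i'\}|}\,\Psi(R\cup\{z_1,\dots,z_r\}).$$
We show that all $r$th differences vanish, by downward induction from $r=t+1$. The case $r=0$ is the lemma.

If $r=t+1$, each $t$-set misses one of the pairs, so its contributions cancel.

Now let $r\le t$. Exchanging one point of $R$ for an unused point changes $D$ by an $(r+1)$th difference, which is zero. Hence $D$ does not depend on $R$. It follows that $D$ telescopes in each pair: if $x,x',x''$ are distinct and avoid the other pairs, then its values at $(x,x')$ and $(x',x'')$ add up to its value at $(x,x'')$.

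Join $x_1$ to $x_1'$ by a path whose steps are right multiplications by elements of $B_0$. Skip the at most $2t-2$ vertices of the path that belong to other pairs. The remaining steps are right multiplications by elements of $B$. By telescoping, we may therefore assume that $x_1'\in x_1\cdot B$. Treating the other pairs in turn, we may assume that $x_i'\in x_i\cdot B$ for all $i$.

By (P3), choose $\gamma$ with $\gamma x_i\in Z_i$ for $1\le i\le r$. By (P4), we can choose $R$ inside $\gamma^{-1}Z_0$. Then $\gamma$ maps each set $R\cup\{z_1,\dots,z_r\}$ into some host. Every term of $D$ is therefore zero. ∎

For each orbit $o$, choose a second uniformly random position $a'(o)$ and a label $\ell(o)\in\{0,1,\dots,s\}$. Give each positive label probability $\rho=n^{-\beta}$. Make all these choices independently of each other and of the $a(o)$.

The $i$th family consists of the moves from $a(o)$ to $a'(o)$ for the orbits with $\ell(o)=i$. Property 1 is clear.

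By Lemma 6(a) and concentration, whp each $(t-1)$-subset of $P_b$ lies in at most $2s\rho m\le m^{1-2\theta}$ edges of $G$ inside $P_b$ whose orbits have positive labels. This gives property 2. It remains to prove completeness.

Fix $i\ge1$, host indices $b,b'$, and $\gamma\in\Gamma$. Put $I=P_b\cap\gamma^{-1}P_{b'}$. By (P4), $|I|\ge n^{1/4}$. Call a $t$-set $e\subseteq I$ *linked* if it lies in an orbit $o\in\mathcal O$ with
$$\ell(o)=i,\qquad a(o)=(b,e),\qquad a'(o)=(b',\gamma e).$$
Each edge of $G$ inside $I$ is linked with probability at least $\rho d^2/2$.

Let $K\subseteq I$ with $t\le|K|<k$. Count the points $x\in I\setminus K$ such that $Sx$ is linked for every $S\in\binom K{t-1}$. By Lemma 6(b), the expected count is at least
$$\tfrac12n^{1/4}(\rho d^2/2)^{2^k}\ge n^{1/10}.$$
By Lemma 6(a) and concentration, whp the count is positive for all choices of $i,b,b',\gamma,K$. Fix an outcome in which this holds, together with property 2 and the conclusion of Lemma 7.

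By adding one point at a time, we see that every $t$-set $T\subseteq I$, whether or not it is an edge, lies in a $k$-set $Q\subseteq I$ all of whose other $t$-subsets are linked.

Now let $\chi$ vanish on the values of the $i$th family. Then $f_b(e)=f_{b'}(\gamma e)$ for every linked $e$. Since $f_b$ sums to zero on $Q$ and $f_{b'}$ sums to zero on $\gamma Q$, we obtain
$$f_b(T)=f_{b'}(\gamma T)\qquad\text{whenever }T\subseteq P_b\text{ and }\gamma T\subseteq P_{b'}.$$

We may therefore define $F(T)=f_b(\gamma T)$, using any $b$ and $\gamma$ with $\gamma T\subseteq P_b$. Such a choice exists by (P2). The function $F$ is invariant and extends every $f_b$, so it is null by Lemma 9. Thus $\chi$ is global. ∎

## 6. Proposition 8 for $t=2$

Here there is a single host $P$, carrying a graph $H$, and $m=n^{(1+\varepsilon)/2}$. Fix any outcome satisfying the conclusion of Lemma 7. Any two vertices then have at least $m^{0.8}$ common neighbours in $H$.

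Call a clique of $G$ *good* if its edges lie in distinct orbits. Call an invariant subgraph $G'\subseteq G$ *dense* if it omits at most $n^{0.9}$ orbits. A dense subgraph has minimum degree $n-o(n)$, so Lemma 6 gives the following.

**(E)** Given $O(1)$ good cliques of size less than $k$ and a dense $G'$, all but $o(n)$ points extend each of these cliques to a good clique whose new edges lie in $G'$.

**Lemma 10.** Let $G'$ be dense. Suppose that $F:G'\to\mathbb Q/\mathbb Z$ is invariant and sums to zero on every good $k$-clique of $G'$. Then, on $G'$,
$$F(xy)=c+\varphi(x)+\varphi(y),\tag{2}$$
where $\binom k2c=0$ and $\varphi:\Gamma\to\mathbb Q/\mathbb Z$ is a homomorphism with $2\varphi=(k-1)\varphi=0$. Conversely, every such formula defines an invariant null function on all pairs.

*Proof.* Take a 4-cycle in $G'$. By (E), there is a $(k-2)$-set that completes each of its four edges to a good clique of $G'$. The alternating sum of the four clique equations shows that $F$ has alternating sum zero around the cycle.

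Hence $\delta(x,x')=F(xz)-F(x'z)$ does not depend on the common neighbour $z$. Any three points have a common neighbour, so $\delta(x,x')=\varphi(x)-\varphi(x')$, where $\varphi(x)=\delta(x,1)$. Therefore $F(xy)-\varphi(x)-\varphi(y)$ takes the same value on adjacent edges. As $G'$ is connected, it is a constant $c$.

By (E), some $(k-1)$-set completes both $\{x\}$ and $\{1\}$ to good cliques of $G'$. Comparing their equations gives $(k-1)\varphi(x)=0$. The equation of any good $k$-clique then gives $\binom k2c=0$.

Fix $\gamma$ and put $E(x)=\varphi(\gamma x)-\varphi(x)$. Invariance gives $E(x)+E(y)=0$ for every edge $xy$ of $G'$. Any two points have a common neighbour, so $E$ is constant, and then $2E=0$. The constant is $E(1)=\varphi(\gamma)$. Thus $\varphi$ is a homomorphism with $2\varphi=0$.

The converse is immediate. ∎

We build the $s$ families one after another, using trims only. At any moment of the construction:

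* an orbit is *used* if it occurs in a trim already selected for any family;
* a vertex of $P$ is *heavy* if it lies in at least $m^{1/2}$ edges of $H$ from used orbits;
* an orbit is *available* if it is unused and its edge in $H$ contains no heavy vertex.

Each family is built in two phases.

**Phase 1.** Look for a good $k$-clique, with all its orbits available, whose value lies outside the subgroup generated by the values of the current family. Add it to the family, and repeat until there is no such clique. Let $X$ be the set of heavy vertices at that moment, and let $G'$ be the union of the orbits then available.

**Phase 2.** For each $x\in X$ in turn, choose an edge $xy$ of $H$ whose orbit is unused and with $y\notin X$. Extend it to a good $k$-clique whose other edges lie in unused orbits of $G'$. Add this clique to the family.

*The construction can be carried out.* Since $\log|A|=O(m)$, Phase 1 adds $O(m)$ cliques to each family. Phase 2 adds at most $|P|$. So at all times there are $O(sm)$ used orbits and $O(sm^{1/2})$ heavy vertices. The number of unavailable orbits is therefore $O(sm^{3/2})\le n^{0.9}$. In particular, $G'$ is dense, and it remains dense when the orbits used later are removed.

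Phase 1 never uses an edge of $H$ at a heavy vertex. The total number of Phase 2 cliques is $O(s^2m^{1/2})$. Hence every vertex always lies in at most $m^{2/3}$ edges of $H$ from used orbits.

Since $H$ has minimum degree at least $m^{0.8}$, the edge $xy$ required in Phase 2 exists. Its extension exists by (E). Property 1 holds by construction, and the bound $m^{2/3}\le m^{1-2\theta}$ gives property 2.

*Each family is complete.* Let $\chi$ vanish on the values of the family, and let $f$ be the associated function on pairs in $P$. Let $F$ be the invariant function on $G$ that agrees with $f$ on $H$.

Because Phase 1 stopped, $F$ sums to zero on every good $k$-clique of $G'$. By Lemma 10, $F$ agrees on $G'$ with an invariant null function $F^*$ of the form (2). By (2) and the definition of $\partial$, there are a constant $c'$ and a function $g$ such that
$$f(xy)-F^*(xy)=c'+g(x)+g(y)\qquad\text{for all distinct }x,y\in P.$$
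This expression vanishes on $H\cap G'$.

Any two vertices of $P\setminus X$ have a common neighbour in $H\cap G'$, because $m^{0.8}>2m^{2/3}+|X|$. So $g$ takes a constant value $g_0$ on $P\setminus X$, and $c'+2g_0=0$.

For $x\in X$, both $F$ and $F^*$ sum to zero on the clique chosen for $x$ in Phase 2. They agree on all its edges other than $xy$, so they also agree on $xy$. Thus $g(x)=g_0$. It follows that $f=F^*$ on all pairs in $P$, so $\chi$ is global. ∎

This completes the proof of Theorem 4.

## 7. Proofs of Theorems 1–3

### Proof of Theorem 1

By Lemma 10 with $G'=G$, condition $(*)$ for $t=2$ amounts to two requirements:

* $\binom k2$ divides $|\mathcal O|$;
* if $k$ is odd and $\Gamma=\mathbb Z_n$ with $n$ even, then the number of orbits with odd difference is even.

Suppose that $n\equiv1\pmod{k(k-1)}$. Then $n$ is odd. For any group of order $n$, the complete graph has $(n-1)/2$ orbits, all with trivial stabilisers. Theorem 4 applies, which proves (b) and the first case of (a).

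Suppose that $n\equiv k\pmod{k(k-1)}$. Take the cosets of the subgroup of order $k$ in $\mathbb Z_n$ as blocks, and let $G$ consist of the remaining pairs. We have $n\equiv k\pmod2$. So the parity requirement does not arise, and the involution, if there is one, lies in the subgroup. Thus the edges of $G$ have trivial stabilisers and $|\mathcal O|=(n-k)/2$. Theorem 4 applies again. Together with the known necessary condition, this proves (a).

For (c), the orbits that a code can use are those of the differences $1,\dots,L$, where $L=\lfloor(n-1)/2\rfloor$. This gives the upper bound
$$\Phi(n,k)\le\Big\lfloor L\Big/\binom k2\Big\rfloor=\Big\lfloor\frac{n-1}{k(k-1)}\Big\rfloor.$$
Let $r$ be the remainder of $L$ modulo $\binom k2$. Discard $r$ of these orbits to form $G$. If $r>0$, we can choose the discarded differences to meet the parity requirement.

By Theorem 4, the upper bound is therefore attained unless $r=0$, $k$ is odd, $n$ is even, and the number $\lfloor n/4\rfloor$ of odd differences is odd. This is exactly the stated exception. In that case a code meeting the bound would use all $L$ orbits, contradicting the necessity of $(*)$. Discarding $\binom k2$ suitably chosen orbits gives a code with one word fewer. ∎

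### Proof of Theorem 3

In both parts $\gcd(n,t)=1$, so all $t$-sets have trivial stabilisers. Take $G$ to be complete.

It suffices to find a divisible $t$-graph $R$ containing exactly $u$ edges from each orbit, where $\gcd(u,k!)=1$. Indeed, for an invariant null $F$, Theorem B then gives $u\sum_oF(o)=0$ and $k!\,F=0$. These imply $(*)$.

For (b), take $R=G$ and $u=n$.

For (a), write $n=(t-1)u$ with $u\equiv1\pmod{k!}$. For $1\le j\le t-1$, put $Y_j=\{(j-1)u,\dots,ju-1\}$ and $Y_{\le j}=Y_1\cup\dots\cup Y_j$. Let
$$R=\Big\{T\in\tbinom{\mathbb Z_n}{t}:\ |T\cap Y_{\le j}|\ge j+1\ \text{ for } 1\le j\le t-1\Big\}.$$

The cycle lemma [Ra] says that an integer sequence with sum $1$ has exactly one cyclic shift whose partial sums are all positive. For any $t$-set $T$, the sequence $(|T\cap Y_j|-1)_j$ has sum $1$, and translation by $u$ shifts it cyclically. So exactly one translate of $T$ by a multiple of $u$ lies in $R$. Hence $R$ contains exactly $u$ edges from each $\mathbb Z_n$-orbit.

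Let $S$ be a $(t-1)$-set. If $|S\cap Y_{\le j}|<j$ for some $j$, then $S$ has degree $0$ in $R$. Otherwise let $j\ge1$ be least with $|S\cap Y_{\le j}|=j$; this equality always holds for $j=t-1$. The neighbours of $S$ are then exactly the $j(u-1)$ points of $Y_{\le j}\setminus S$. So all $(t-1)$-degrees are divisible by $k!$.

For an $i$-set $I$ with $i<t$, we have
$$(t-i)\deg_R(I)=\sum_{S\supseteq I,\ |S|=t-1}\deg_R(S)\equiv 0\pmod{k!}.$$
Since $(t-i)\binom{k-i}{t-i}$ divides $k!$, the $t$-graph $R$ is divisible. ∎

### Proof of Theorem 2

The congruence is the admissibility condition, so it is necessary. Suppose it holds. Since $3\nmid n$, triples have trivial stabilisers. They form $(n-1)(n-2)/6$ orbits, and this number is odd exactly when $4\mid n$.

If $4\mid n$, take the translates of $\{0,n/4,n/2,3n/4\}$ as blocks. They cover one orbit of triples. If the number of remaining orbits is $2$ modulo $4$, also take the translates of $\{0,1,n/2,n/2+1\}$. They cover two more orbits. No triple is covered twice.

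Let $G$ consist of the uncovered triples. Then $G$ is divisible, each pair lies in $O(1)$ non-edges, and $4$ divides $|\mathcal O|$. The two kinds of blocks reduce the degree of $\{0,n/2\}$ by $2$ and $4$ respectively. So this pair has degree divisible by $4$ in $G$.

We verify $(*)$ separately for the $3$-primary and $2$-primary parts of an invariant null function $F$. Theorem B gives $n\sum_oF(o)=\sum_{T\in G}F(T)=0$. Since $3\nmid n$, this settles the $3$-primary part.

Now let $F$ be $2$-primary. For any triples $T,T'$, the vectors $12T$ and $6(T-T')$ are divisible. Hence $4F=0$ and $2F$ is constant. A constant function killed by $4$ is null and contributes zero to $(*)$, since $4$ divides $|\mathcal O|$. After subtracting such a constant, we may assume that $2F=0$.

Put $g(xy)=F(\{0,x,y\})$ for $x,y\ne0$, and $g(0x)=0$. Nullity gives
$$F(xyz)=g(xy)+g(yz)+g(xz).$$
Adding $\psi(x)+\psi(y)$ to $g(xy)$, where $2\psi=0$, preserves this identity. So we may assume that $g$ vanishes along the path $0,1,\dots,n-1$.

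The sum of $g$ around a cycle equals the sum of $F$ over a triangulation of the cycle, so it is invariant under translation. Comparing the cycle $(0,1,\dots,n/2)$ with its translate by $n/2$ shows that $g$ also vanishes on $\{n-1,0\}$. For any other pair, $g(xy)$ is now the sum of $g$ around the cycle $(x,x+1,\dots,y)$. Therefore $g$ is invariant.

Counting orbits of incident pairs and triples gives
$$\sum_{o\in\mathcal O}F(o)=\sum_S\frac{\deg_G(S)}{|\mathrm{Stab}(S)|}\,g(S),$$
where $S$ runs over representatives of the orbits of pairs. If $S$ has trivial stabiliser, its coefficient is even because $G$ is divisible. The only other case is $S=\{0,n/2\}$, whose stabiliser has order $2$ and whose degree is divisible by $4$.

So the sum is zero, and $(*)$ holds. The translates of the difference family given by Theorem 4 complete the system. ∎

## References

[ALM] N. Alon, N. Linial, R. Meshulam, Additive bases of vector spaces over prime fields, *J. Combin. Theory Ser. A* 57 (1991).

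[BS] M. Buratti, D. R. Stinson, New results on modular Golomb rulers, optical orthogonal codes and related structures, arXiv:2007.01908.

[Bu] M. Buratti, Recursive constructions for difference matrices and relative difference families, *J. Combin. Des.* 6 (1998).

[BW] E. F. Brickell, V. K. Wei, Optical orthogonal codes and cyclic block designs, *Congr. Numer.* 58 (1987).

[Ch] Y. M. Chee, A $G$-invariant Erdős–Hanani theorem with applications to optical orthogonal and constant-weight codes, arXiv:2610.10973.

[CSW] F. R. K. Chung, J. A. Salehi, V. K. Wei, Optical orthogonal codes: design, analysis and applications, *IEEE Trans. Inform. Theory* 35 (1989).

[DL] P. J. Dukes, A. C. H. Ling, Pairwise balanced designs with prescribed minimum dimension, arXiv preprint, January 2014.

[FC] T. Feng, Y. Chang, Constructions for cyclic 3-designs and improved results on cyclic Steiner quadruple systems, *J. Combin. Des.* 19 (2011).

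[GJ] J. E. Graver, W. B. Jurkat, The module structure of integral designs, *J. Combin. Theory Ser. A* 15 (1973).

[GKLO] S. Glock, D. Kühn, A. Lo, D. Osthus, The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$, arXiv:1611.06827.

[Go] D. H. Gottlieb, A certain class of incidence matrices, *Proc. Amer. Math. Soc.* 17 (1966).

[Ke1] P. Keevash, The existence of designs, arXiv:1401.3665 (2024 version).

[Ke2] P. Keevash, A short proof of the existence of designs, arXiv preprint, 2024. The greedy choice of generators in Phase 1 of Section 6 adapts a device from this paper.

[KKW] M. Kiermaier, V. Krčadinac, A. Wassermann, Steiner 3-designs as extensions, arXiv:2509.23483.

[LF] H. Liu, T. Feng, The existence of symmetric cyclic Steiner quadruple systems, arXiv:2610.25951.

[LMP] V. F. Lev, M. E. Muzychuk, R. Pinchasi, Additive bases in abelian groups, *Int. J. Number Theory* 6 (2010).

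[Pe] R. Peltesohn, Eine Lösung der beiden Heffterschen Differenzenprobleme, *Compositio Math.* 6 (1939).

[Ra] G. N. Raney, Functional composition patterns and power series reversion, *Trans. Amer. Math. Soc.* 94 (1960).

[TV] T. Tao, V. Vu, *Additive Combinatorics*, Cambridge University Press, 2006.

[W1] R. M. Wilson, Cyclotomy and difference families in elementary abelian groups, *J. Number Theory* 4 (1972).

[W2] R. M. Wilson, The necessary conditions for $t$-designs are sufficient for something, *Utilitas Math.* 4 (1973).

[ZFW] M. Zhang, T. Feng, X. Wang, The existence of cyclic $(v,4,1)$-designs, arXiv:2206.06751.

[ZZC] C. Zhao, B. Zhao, Y. Chang, T. Feng, X. Wang, M. Zhang, Cyclic relative difference families with block size four and their applications, arXiv:2306.11997.
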